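\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbK}{\mathbb K}
\newcommand{\rest}{{\restriction}}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[Conjugacy of homeomorphisms of the pseudoarc]{Conjugacy of homeomorphisms of the pseudoarc\\ is a complete orbit equivalence relation}
\author{Claude}
\date{Autonomous unpublished manuscript}

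\begin{abstract}
We determine the complexity of the conjugacy problem in the homeomorphism group of the pseudoarc $P$: every orbit equivalence relation of a Polish group is Borel reducible to it. In particular, homeomorphisms of $P$ cannot be classified by countable structures, and hence not by automorphisms of a projective Fra\"iss\'e limit. We also show that every Polish group is a quotient of a closed subgroup of $\Homeo(P)$.
\end{abstract}

\maketitle

\section{Introduction}

Our main result says that classifying homeomorphisms of the pseudoarc up to conjugacy is as hard as any classification problem given by an action of a Polish group.

\begin{theorem}\label{T:main}
Let $P$ be the pseudoarc. The orbit equivalence relation of every Borel action of a Polish group on a standard Borel space is Borel reducible to the conjugacy relation of $\Homeo(P)$.

The reduction can be chosen so that, for each homeomorphism in its range, the set of fixed points is the union of a subcontinuum and a point, and all other points are wandering.
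\end{theorem}

Here a {\bf Borel reduction} of an equivalence relation $\mathcal E$ to an equivalence relation $\mathcal F$ is a Borel map $\varphi$ with $x\mathcal Ey\Leftrightarrow\varphi(x)\mathcal F\varphi(y)$. An orbit equivalence relation to which all others are Borel reducible is called {\bf complete}. Conjugacy is itself an orbit equivalence relation, so Theorem~\ref{T:main} determines its complexity exactly. The {\bf pseudoarc} is the unique nondegenerate chainable hereditarily indecomposable continuum \cite{Bi}.

The complexity of conjugacy is known for several classical spaces. For the arc \cite{Hj} and the Cantor set \cite{CG}, it equals that of isomorphism of countable graphs. Bruin and Vejnar \cite{BV} proved the same for continuous self-maps of the arc. For recent work on minimal homeomorphisms of the Cantor set, see \cite{Dai,Dek}. Hjorth \cite{Hj} showed that homeomorphisms of the square are not classifiable by countable structures, and Bruin and Vejnar \cite{BV} showed that conjugacy is complete for the Hilbert cube. By Theorem~\ref{T:main}, the pseudoarc behaves like the Hilbert cube, although it is an inverse limit of arcs.

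Earlier work on conjugacy in $\Homeo(P)$ concerns large classes. Bice and Malicki \cite{BM} found a dense conjugacy class, and Po\'or and Solecki \cite{PS} found dense diagonal conjugacy classes in all countable powers. The approach of \cite{PS} is to replace $\Homeo(P)$ by the more combinatorial group $\Aut(\bbP)$, where $\bbP$ is the pre-pseudoarc of Irwin and Solecki \cite{IS}. As evidence that this replacement lowers complexity, Po\'or and Solecki construct a homeomorphism of $P$ with no conjugate in $\Aut(\bbP)$. Theorem~\ref{T:main} shows that the loss cannot be repaired by any Borel coding, or by passing to another Fra\"iss\'e class.

\begin{corollary}\label{C:main}
Conjugacy in $\Homeo(P)$ is a complete analytic set, and it is not classifiable by countable structures. It is not Borel reducible to conjugacy in $\Aut(\bbK)$ for any projective Fra\"iss\'e limit $\bbK$.
\end{corollary}

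Indeed, $\Aut(\bbK)$ is isomorphic to a closed subgroup of $S_\infty$, so its orbit equivalence relations are classifiable by countable structures \cite{BK}. A complete orbit equivalence relation is not so classifiable \cite{Hj}, and it is a complete analytic set because graph isomorphism reduces to it.

Our second result concerns the group itself. Lewis \cite{Le83} proved that $\Homeo(P)$ contains no nondegenerate continuum, so not even $\R$ embeds into it. For quotients of subgroups there is no obstruction at all.

\begin{theorem}\label{T:quot}
There is $f\in\Homeo(P)$ such that every Polish group is a topological quotient of a closed subgroup of the centralizer of $f$.
\end{theorem}

For Polish groups having all Polish groups as quotients, and their relation to complete orbit equivalence relations, see \cite{Di,DLP}.

We prove Theorem~\ref{T:main} by reducing to conjugacy the isometry relation of separable Banach spaces, which is complete by a theorem of Melleray \cite{Me}. There are three steps. In Section~\ref{S:ban}, we code a Banach space by a zero-dimensional compactum with a sequence of integer labels. Isometries give homeomorphisms that change the labels very little, while any homeomorphism that does not change them drastically gives an isometry. In Section~\ref{S:lim}, we build a projective Fra\"iss\'e limit of marked lines. It is a pseudoarc with a shift, and all homeomorphisms that change labels very little extend to it and commute with the shift. In Section~\ref{S:conj}, we replace the attracting fixed point of the shift by a pseudoarc of fixed points. Orbits approach this pseudoarc along routes that spell out the labels.

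Several ideas come from earlier work. The lifting of isometries in Section~\ref{S:ban} is a discrete relative of the lifting theorem for quotients of $\ell_1$ of Lindenstrauss and Rosenthal \cite{LR}. The shift is modeled on the example of Bellamy and Lewis \cite{BL}, who compactified the universal cover of the pseudocircle to a pseudoarc. Our condition on marks is a special case of the preservation of types of Solecki and Tsankov, presented in \cite{PS}. The use of graphs of maps in the proof of Theorem~\ref{T:lim} follows Klee's trick for extending homeomorphisms. Asymptotic equality of sequences was used against classification by countable structures in \cite{Hj,KV}. We also rely on theorems of Lewis \cite{Le85} and of Hoehn and Oversteegen \cite{HO}, which are stated in Appendix~\ref{A:cont}.

\subsection*{Notation and conventions}
We let $\N=\{1,2,\dots\}$ and $Q=[0,1]^\N$. Banach spaces are real and separable. They are coded as closed subspaces of $C(2^\N)$, with the Effros Borel structure. Isometries are linear and onto, and $\Iso(E)$ has the topology of pointwise convergence. A subcontinuum $F$ of a space is {\bf terminal} if every subcontinuum meeting $F$ contains $F$ or is contained in $F$.

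In Sections~\ref{S:ban} and~\ref{S:lim}, $(N_k)_{k\in\N}$ is an arbitrary sequence of integers $\geq2$, and
\[
\Omega=\prod_{k\in\N}\{0,1,\dots,N_k\}.
\]
The sequence will be chosen in Section~\ref{S:conj}.

\section{Banach spaces and labelled compacta}\label{S:ban}

\begin{definition}
A {\bf labelled compactum} is a pair $(K,\theta)$, where $K\subseteq2^\N$ is nonempty and closed and $\theta\colon K\to\Omega$ is continuous. We identify it with the graph of $\theta$, a compact subset of $2^\N\times\Omega$. Given $(K,\theta)$ and $(K',\theta')$, a homeomorphism $h\colon K\to K'$ is
\begin{enumerate}
\item[---] {\bf tight} if $|\theta'_k(h(x))-\theta_k(x)|\leq1$ for all $k$ and all $x\in K$;
\item[---] {\bf loose} if, for all large $k$, no $x\in K$ satisfies $\{\theta_k(x),\theta'_k(h(x))\}=\{0,N_k\}$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{T:ban}
There is a Borel assignment of labelled compacta $(K_E,\theta^E)$ to Banach spaces $E$ with the following properties.
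\begin{enumerate}
\item[(i)] If $E$ and $E'$ are isometric, there is a tight homeomorphism $K_E\to K_{E'}$.
\item[(ii)] If there is a loose homeomorphism $K_E\to K_{E'}$, then $E$ and $E'$ are isometric.
\item[(iii)] For each $E$, there are a closed subgroup $\mathcal A$ of $\Homeo(K_E)$, a Borel subgroup $\mathcal B$ of $\mathcal A$ containing all loose elements of $\mathcal A$, and a Borel homomorphism $\gamma\colon\mathcal B\to\Iso(E)$ that maps the set of tight elements of $\mathcal B$ onto $\Iso(E)$.
\end{enumerate}
\end{theorem}

Throughout the proof, primes indicate objects associated with $E'$.

\subsection{Lifting isometries to permutations}

Put
\[
R_j=2\cdot16^j(N_{3j-2}+N_{3j-1}),\qquad r_1=1,\qquad r_j=2^{-jR_j}r_{j-1}\quad(j\geq2).
\]
Then, for every constant $\kappa$,
\begin{equation}\label{E:sum}
\sum_{j\geq2}4^{\kappa R_j}\,r_j/r_{j-1}<\infty .
\end{equation}

Fix pairwise disjoint countably infinite sets $I,D_1,D_2,\dots$. Let $D=\bigcup_jD_j$ and $W=I\cup D$. Elements of $D_j$ are said to have {\bf level} $j$. Let $V_j$ be the free abelian group with basis $D_1\cup\dots\cup D_j$, and let $|\cdot|$ be the sum of the absolute values of the coefficients. Consider the group
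\[
L=\Big\{m=(m_j)\in\prod_j\Z[D_j]:\ \|m\|=\sum_jr_j|m_j|<\infty\Big\},
\]
with the topology given by $\|\cdot\|$. We regard $V_j$ as a subgroup of $L$ and write $m\rest j=m_1+\dots+m_j$. The union of the $V_j$ is dense in $L$.

A {\bf transvection} of $V_j$ is an automorphism that sends one basis element $d$ to $d\pm c$, where $c$ is a basis element of higher level than $d$, and fixes the other basis elements. It increases $|\cdot|$ at most twofold, and it fixes $D_j$ pointwise.

\begin{lemma}\label{L:ext}
Let $T_j\in\Aut(V_j)$, $j\in\N$, be such that $T_j$ permutes $D_j$ and $T_{j+1}(u)\rest j=T_j(u\rest j)$ for $u\in V_{j+1}$. Assume that, for some $\kappa$, we have $|T_j^{\pm1}u|\leq2^{\kappa R_j}|u|$ for all $j$ and $u$. Then the formula $(Tm)\rest j=T_j(m\rest j)$ defines a topological automorphism $T$ of $L$.
\end{lemma}

\begin{proof}
We have $|(Tm)_1|=|m_1|$ and, for $j\geq2$,
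\[
|(Tm)_j|\leq|m_j|+2^{\kappa R_j}\big|m\rest(j-1)\big|\leq|m_j|+2^{\kappa R_j}\|m\|/r_{j-1}.
\]
By \eqref{E:sum}, $\|Tm\|$ is at most a constant times $\|m\|$. The same applies to the inverses.
\end{proof}

Let $E$ be a Banach space. For each $j$, choose vectors $v_d$, $d\in D_j$, in the open ball of radius $r_j$, so that every nonempty open subset of this ball contains $v_d$ for infinitely many $d\in D_j$. The map $d\mapsto v_d$ extends to a continuous homomorphism $\ev\colon L\to E$. By successive approximation,
\begin{equation}\label{E:exp}
\text{if $J\subseteq\N$ is infinite and $\|x\|<r_{\min J}$, then $x=\sum_{k\in J}v_{c_k}$ for some $c_k\in D_k$.}
\end{equation}
In particular, $\ev$ is onto. Let $\partial\colon I\to L$ list all $m\in\bigcup_jV_j$ with $\|\ev(m)\|<1$, each of them infinitely often. We need two properties of $\partial$.
\begin{enumerate}
\item[($\partial$1)] The set $F=\{m\in L:\|\ev(m)\|\leq1\}$ consists exactly of the limits of sequences $\partial(i_n)$ with the $i_n$ distinct.
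\item[($\partial$2)] Each $u\in V_j$ equals $\partial(i)\rest j$ for infinitely many $i$.
\end{enumerate}
For ($\partial$1), given $m\in F$, add to it a basis element $c$ of high level with $v_c$ close to a small negative multiple of $\ev(m)$, and then truncate. For ($\partial$2), consider $u+nc$, where $n$ is large and $c\in D_{j+1}$ has $v_c$ close to $-\ev(u)/n$.

A {\bf $j$-table} is a map $y\colon I\to V_j$. A {\bf move} either composes a table with a transvection, or adds $\pm c$, for a basis element $c$, to one value of the table. Let $\dist(y,z)\leq\infty$ be the least number of moves leading from $y$ to $z$. Define the $j$-table $o_j$ and the countable set $Y_j$ by
\[
o_j(i)=\partial(i)\rest j,\qquad Y_j=\{y:\dist(y,o_j)<\infty\}.
\]

Let $\sigma$ be a permutation of $W$ preserving $I$ and each $D_j$. It acts on $V_j$, and it acts on $j$-tables by $(\sigma y)(\sigma i)=\sigma(y(i))$. This action preserves $\dist$. Given $E$ and $E'$, put
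\[
\Delta_j(\sigma)=\dist(\sigma o_j,o'_j).
\]
We call $\sigma$ {\bf admissible} (from $E$ to $E'$) if all $\Delta_j(\sigma)$ are finite, that is, if $\sigma Y_j=Y'_j$ for all $j$. We call it {\bf moderate} if $\sup_j\Delta_j(\sigma)/R_j<\infty$. Both properties are preserved by compositions and inverses.

\begin{lemma}\label{L:down}
Each moderate $\sigma$ induces an isometry $g_\sigma\colon E\to E'$. The map $\sigma\mapsto g_\sigma$ is Borel and respects composition.
\end{lemma}

\begin{proof}
Write $\Delta_j=\Delta_j(\sigma)$, and take $\Delta_j$ moves leading from $\sigma o_j$ to $o_j'$. Let $T_j$ be $\sigma$ followed by the transvections occurring among these moves. Then $|T_j^{\pm1}u|\leq2^{\Delta_j}|u|$ and
\begin{equation}\label{E:err}
\sum_{i\in I}\big|o'_j(\sigma i)-T_j(o_j(i))\big|\leq\Delta_j2^{\Delta_j}\leq4^{\Delta_j}.
\end{equation}
So $o'_j(\sigma i)=T_j(o_j(i))$ for all but finitely many $i$. By ($\partial$2), this property determines $T_j$, and it implies $T_{j+1}(u)\rest j=T_j(u\rest j)$. Lemma~\ref{L:ext} gives a topological automorphism $T$ of $L$. By \eqref{E:err} and \eqref{E:sum},
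\[
\sum_{i\in I}\|\partial'(\sigma i)-T\partial(i)\|\leq\sum_jr_j4^{\Delta_j}<\infty.
\]
Thus $T(F)=F'$ by ($\partial$1). Since $\ker\ev=\{m:\Z m\subseteq F\}$, there is an additive bijection $g_\sigma\colon E\to E'$ with $g_\sigma\circ\ev=\ev'\circ T$, and it maps the closed unit ball onto the closed unit ball. Being $\mathbb Q$-linear, $g_\sigma$ preserves the norm, so it is an isometry. The last assertion follows from the property determining $T_j$.
\end{proof}

\begin{lemma}\label{L:up}
Each isometry $g\colon E\to E'$ equals $g_\sigma$ for some $\sigma$ with $\Delta_j(\sigma)\leq16^j$ for all $j$.
\end{lemma}

\begin{proof}
The sets $J_n=\{2^n(2l+1):l\geq0\}$, $n\in\N$, are pairwise disjoint. Define $\sigma$ on $D$ by back-and-forth. At step $n$, match two elements $d_n$ and $d_n'=\sigma d_n$ of the same level, this level being at most $n$, so that $\|gv_{d_n}-v'_{d'_n}\|<r_{2^n}$. By \eqref{E:exp},
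\[
gv_{d_n}=v'_{d'_n}+\sum_{k\in J_n}v'_{c_k},\qquad c_k\in D_k.
\]
For $k\in J_n$, let $t_k$ be the transvection $d_n'\mapsto d_n'+c_k$. For other $k$, let $t_k$ be the identity. Put $T_j=t_1\circ\dots\circ t_j\circ\sigma\in\Aut(V_j)$. Then $|T_j^{\pm1}u|\leq2^j|u|$, and Lemma~\ref{L:ext} gives an automorphism $T$ of $L$. Since $t_l$ fixes $c_k$ for $l<k$, we have $Td_n=d_n'+\sum_{k\in J_n}c_k$. Hence $\ev'\circ T=g\circ\ev$.

Now define $\sigma$ on $I$ by back-and-forth. If step $n$ treats an element $i$ of the domain, choose $l\geq\max(n,|\partial(i)|)$ so large that $\|\ev'((T\partial(i))\rest l)\|<1$. Match $i$ with an unused $i'$ such that $\partial'(i')=(T\partial(i))\rest l$. If step $n$ treats an element $i'$ of the range, proceed in the same way with $T^{-1}$. In either case, $o'_j(i')-T_j(o_j(i))$ is zero for $j\leq l$ and has norm at most $j4^j$ for $j>l$. So only the steps $n<j$ cause discrepancies in the $j$-tables, and $\Delta_j(\sigma)\leq j+j^24^j\leq16^j$. The maps $T_j$ have the determining property from the proof of Lemma~\ref{L:down}, so $g_\sigma=g$.
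\end{proof}

\subsection{The compacta}

Let $\mathcal S=\prod_j(Y_j\times W)$, with elements written as $s=(y_j,w_j)_{j\in\N}$. Consider the following conditions on $s$, for all values of the indices and all $n\in\Z\setminus\{0\}$:
\begin{gather*}
w_j\in I;\qquad w_j\in D_l;\qquad w_j=w_k;\\
w_k\in I,\ w_l\in D,\text{ and $w_l$ has coefficient $n$ in $y_j(w_k)$}.
\end{gather*}
List them independently of $E$, each one infinitely often. Let $\Sigma_j\subseteq\mathcal S$ be the set defined by the $j$-th condition. Let $\mathfrak B$ be the Boolean algebra generated by the sets $\Sigma_j$ and the sets
\[
\{s:w_j=w\}\quad(w\in W),\qquad\{s:\dist(y_j,y)\leq n\}\quad(y\in Y_j,\ n\geq0).
\]
We name each $y\in Y_j$ by the finite sequences of moves leading to it from $o_j$. The generators are then indexed by a countable set that does not depend on $E$, and their indicator functions map $\mathcal S$ injectively to $2^\N$. Let $K_E$ be the closure of the image. We regard $\mathcal S$ as a dense subset of $K_E$ and identify $\mathfrak B$ with the algebra of clopen subsets of $K_E$.

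Every set in $\mathfrak B$ depends on finitely many coordinates. A {\bf cylinder of length $m$} is a set obtained by fixing $(y_j,w_j)$ for $j\leq m$. Cylinders belong to $\mathfrak B$, and those containing a given $s\in\mathcal S$ form a neighborhood basis at $s$.

Put $d_j(s)=\lceil16^{-j}\dist(y_j,o_j)\rceil$, and define $\theta=\theta^E$ by
\begin{gather*}
\theta_{3j-2}=\min(d_j,N_{3j-2}),\qquad
\theta_{3j-1}=\min\big(\max(d_j-N_{3j-2},0),N_{3j-1}\big),\\
\theta_{3j}=N_{3j}\cdot1_{\Sigma_j}.
\end{gather*}
These functions are $\mathfrak B$-measurable, so they extend continuously to $K_E$.

By the Kuratowski--Ryll-Nardzewski theorem, $(v_d)$ and $\partial$ can be chosen as Borel functions of $E$. Whether a given Boolean combination of generators is nonempty is a Borel condition on $\partial$. So $E\mapsto(K_E,\theta^E)$ is Borel.

\begin{proof}[Proof of Theorem~\ref{T:ban}]
(i) An admissible $\sigma$ acts coordinatewise as a bijection $\mathcal S\to\mathcal S'$ that maps $\mathfrak B$ onto $\mathfrak B'$ and $\Sigma_j$ onto $\Sigma_j'$. So it induces a homeomorphism $h_\sigma\colon K_E\to K_{E'}$. For $\sigma$ as in Lemma~\ref{L:up}, we have $|d_j'(\sigma s)-d_j(s)|\leq1$. Hence $h_\sigma$ is tight.

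(ii) Identify $K_E$ with $K_{E'}$ by a loose homeomorphism. This space now has two dense subsets $\mathcal S$ and $\mathcal S'$, and two kinds of cylinders. Since each condition is listed infinitely often, $\Sigma_j=\Sigma'_j$ for all $j$. Consider the clopen sets
\[
O_j=\{\theta_{3j-2}=0\},\qquad G_j=\{\theta_{3j-1}=0\},\qquad H_j=\{\theta_{3j-1}<N_{3j-1}\},
\]
which depend only on $y_j$, and their primed versions. By looseness, there is $j_0$ such that, for $j\geq j_0$,
\begin{equation}\label{E:OGH}
O_j\subseteq G_j',\qquad O_j'\subseteq G_j,\qquad G_j\cup G'_j\subseteq H_j\cap H_j'.
\end{equation}
Call a cylinder of length $m$, of either kind, {\bf good} if it is contained in $G_j\cup G'_j$ whenever $j_0\leq j\leq m$. Cylinders of length $j_0-1$ are good.

Let $U$ be a good unprimed cylinder of length $m\geq j_0-1$, and let $w\in W$. Let $U^+\subseteq U$ be obtained by fixing the next coordinate to be $(o_{m+1},w)$. As a member of $\mathfrak B'$, the set $U^+$ depends on the first $m'$ primed coordinates, for some $m'>m$. The clopen set $U^+\cap\bigcap_{m<j\leq m'}O_j$ is nonempty, so it contains some $s'\in\mathcal S'$. The primed cylinder $U'$ of length $m'$ containing $s'$ is a subset of $U^+$. For $m<j\leq m'$, we have $s'\in G_j'$ by \eqref{E:OGH}, and so $U'\subseteq G_j'$. Thus $U'$ is good. The same construction works with the two kinds of cylinders interchanged.

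Alternating, we obtain a decreasing sequence of good cylinders, with every $w\in W$ used on both sides. Its intersection is a single point, which is both some $s=(y_j,w_j)\in\mathcal S$ and some $s'=(y'_j,w'_j)\in\mathcal S'$. Both $(w_j)$ and $(w_j')$ enumerate $W$, and $s$ and $s'$ satisfy the same conditions from our list. Hence $\sigma w_j=w'_j$ defines a permutation of $W$ that preserves $I$ and each $D_l$ and satisfies $\sigma y_j=y_j'$ for all $j$. So $\sigma$ is admissible. For $j\geq j_0$, our point lies in $H_j\cap H_j'$ by \eqref{E:OGH}. Therefore
\[
\Delta_j(\sigma)\leq\dist(o_j,y_j)+\dist(y_j',o_j')\leq R_j.
\]
Thus $\sigma$ is moderate, and Lemma~\ref{L:down} gives an isometry.

(iii) The admissible permutations from $E$ to $E$ form the automorphism group of a countable structure on $W\cup\bigcup_jY_j$, whose relations give the sorts and the coefficients of the tables. So they form a Polish group. The homomorphism $\sigma\mapsto h_\sigma$ is continuous. It is a topological embedding, since $\sigma w$ and $\sigma y$ can be read from the images of the clopen sets $\{w_1=w\}$ and $\{y_j=y\}$. Its range $\mathcal A$ is therefore closed. Let $\mathcal B=\{h_\sigma:\sigma\text{ is moderate}\}$ and $\gamma(h_\sigma)=g_\sigma$. If $h_\sigma$ is loose, apply it to a point with $y_j=o_j$ for all $j$. This gives $\Delta_j(\sigma)\leq16^jN_{3j-2}$ for large $j$, so $h_\sigma\in\mathcal B$. The remaining assertions follow from Lemmas~\ref{L:down} and~\ref{L:up} and the proof of (i).
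\end{proof}

\section{A projective Fra\"iss\'e limit of marked lines}\label{S:lim}

The next theorem provides one dynamical system to which all tight homeomorphisms extend.

\begin{theorem}\label{T:lim}
There exist a chainable hereditarily indecomposable continuum $\ov M$, a continuous surjection $q\colon\ov M\to[-\infty,\infty]$ with totally disconnected fibers, a homeomorphism $S$ of $\ov M$, continuous $1$-periodic functions $U_k\colon\R\to[0,1]$ vanishing on $\Z$, and an embedding $\iota\colon2^\N\times\Omega\to\ov M$, such that the following hold with $M=q^{-1}(\R)$.
\begin{enumerate}
\item[(i)] The fibers of $q$ over $\pm\infty$ are single points, $qS=q+1$, and $\Psi=M/\langle S\rangle$ is a one-dimensional continuum.
\item[(ii)] The number $t=q\iota(x,\omega)$ lies in $(0,1)$, and $U_k(t)=\omega_k/N_k$ for all $k$. On any nondegenerate interval containing $t$, the function $U_k$ takes both values $0$ and $1$, for all large $k$.
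\item[(iii)] For each tight homeomorphism $h\colon(K,\theta)\to(K',\theta')$, there is $H\in\Homeo(\ov M)$ commuting with $S$ such that
\[
H\iota(x,\theta(x))=\iota\big(h(x),\theta'(h(x))\big)\quad\text{for }x\in K,
\]
and, on $M$, we have $\lfloor qH\rfloor=\lfloor q\rfloor$ and $|U_kqH-U_kq|\leq1/N_k$ for all $k$.
\end{enumerate}
\end{theorem}

\subsection{The category and its limit}

Piecewise linear maps will always have rational breakpoints and rational coefficients. A {\bf line map} is a continuous piecewise linear map $p\colon\R\to\R$ that is constant on no interval and satisfies $p(t+1)=p(t)+1$. Its values at local extrema are its {\bf turning values}. We fix the Cantor set
\[
C=\{-1,0,1\}^\N\times2^\N.
\]

\begin{definition}
A {\bf marking} is a locally constant function $x\colon C\to\mathbb Q\cap[0,1)$. A {\bf morphism} $p\colon x'\to x$ between markings is a line map such that
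\begin{enumerate}
\item[(M1)] $p(0)=0$, and $p(t)\leq1$ for all $t\leq1$;
\item[(M2)] for each $c\in C$, we have $p(x'(c))=x(c)$ and, as $t$ increases from $x'(c)$, the value $p(t)$ stays $\geq x(c)$ until it first reaches $1$.
\end{enumerate}
\end{definition}

For a morphism $p\colon x'\to x$ and $s\in[x(c),1]$, let $\phi_p(c,s)$ be the least $t\geq x'(c)$ with $p(t)=s$. Then $\phi_p(c,s)\leq1$, and $p$ maps $[x'(c),\phi_p(c,s)]$ onto $[x(c),s]$. It follows that morphisms are closed under composition and that
\begin{equation}\label{E:hit}
\phi_{p\circ p'}(c,s)=\phi_{p'}\big(c,\phi_p(c,s)\big).
\end{equation}

This category is countable, and it has the amalgamation property by Lemma~\ref{L:amal}. The usual bookkeeping produces markings $x_n$, $n\geq0$, with $x_0\equiv0$, and morphisms $p_n\colon x_{n+1}\to x_n$ with the following property, where $p_{n,m}=p_n\circ\dots\circ p_{m-1}$.
\begin{enumerate}
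\item[(G)] For each morphism $p\colon x\to x_n$ and all large $m$, there is a morphism $r\colon x_m\to x$ with $p\circ r=p_{n,m}$.
\end{enumerate}
Extend each $p_n$ to $[-\infty,\infty]$, and let $\ov M=\varprojlim([-\infty,\infty],p_n)$, with projections $\pi_n$. Put $q=\pi_0$ and $q_n=p_{0,n}$. Let $S$ add $1$ to all coordinates. Then $\ov M$ is chainable, the fibers of $q$ are inverse limits of finite sets, and $\Psi$ is the inverse limit of the circles $\R/\Z$. So Theorem~\ref{T:lim}(i) holds.

\begin{lemma}\label{L:hi}
The continuum $\ov M$ is hereditarily indecomposable.
\end{lemma}

\begin{proof}
Suppose that subcontinua $A$ and $B$ meet and neither contains the other. For some $n$, the same is true of the intervals $\pi_nA$ and $\pi_nB$. Interchanging $A$ and $B$ if necessary, we find rationals $u<u'<v'<v$ with $u,u'\in\pi_nA\setminus\pi_nB$ and $v',v\in\pi_nB\setminus\pi_nA$. For $m>n$, move monotonically from a point of $\pi_mA$ where $p_{n,m}=u$ to a point of $\pi_mB$ where $p_{n,m}=v$. We remain in $\pi_mA\cup\pi_mB$, and after leaving $\pi_mA$ we do not return to it. So along the way $p_{n,m}$ does not take the value $v'$ and later the value $u'$.

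Take $\delta$ with $1/\delta\in\N$ and $2\delta<\min(u'-u,v-v')$. Let $p$ be a line map that, on each interval $[i\delta,(i+1)\delta]$, rises from $i\delta$ to the peak value $i\delta+v-u-\delta$ and then falls to $(i+1)\delta$. Fix $i$ with $i\delta\leq u<(i+1)\delta$. The value $u$ is taken only to the left of the $i$-th peak, and the value $v$ only to the right of $(i+1)\delta$. The $i$-th peak value exceeds $v'$, and $p((i+1)\delta)<u'$. So along every path in $\R$ from $p^{-1}(u)$ to $p^{-1}(v)$, the map $p$ takes the value $v'$ and later the value $u'$.

Translate the domain of $p$ so that $1$ is the least point with $p=1$. Let $x(c)$ be the largest $t<1$ with $p(t)=x_n(c)$. Then $p\colon x\to x_n$ is a morphism. By (G), some $p_{n,m}$ has the form $p\circ r$, which contradicts the first paragraph.
\end{proof}

For $s\in[x_n(c),1]$, let $e^n(c,s)\in M$ be the point whose $m$-th coordinate, for $m>n$, is $\phi_{p_{n,m}}(c,s)$. By \eqref{E:hit}, this is a point of the inverse limit. Writing $e=e^0$, we have
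\begin{equation}\label{E:e}
qe(c,s)=s,\qquad e(c,s)=e^n\big(c,\phi_{q_n}(c,s)\big).
\end{equation}

\begin{lemma}\label{L:hom}
{}\
\begin{enumerate}
\item[(i)] For each $g\in\Homeo(C)$, there is $\hat g\in\Homeo(\ov M)$ commuting with $S$ such that $q\hat g=q$ and $\hat ge(c,s)=e(gc,s)$.
\item[(ii)] Let $\beta$ be an increasing line map fixing $0$ and all values of $x_n$. There is $B\in\Homeo(\ov M)$ commuting with $S$ such that $\pi_nB=\beta\pi_n$ and $Be^n(c,s)=e^n(c,\beta s)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that two sequences of morphisms, indexed by $m\geq n$, satisfy (G) and have the same marking at index $n$. Applying (G) to them alternately, we obtain an infinite commuting zigzag of morphisms between them. The zigzag induces a homeomorphism of the limits that commutes with the shifts and preserves the $n$-th coordinate. By \eqref{E:hit}, it sends each point $e^n(c,s)$ of one limit to the corresponding point of the other.

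For (i), take $n=0$ and compare $(x_m,p_m)$ with $(x_m\circ g,p_m)$. In the latter sequence, the role of $e(c,s)$ is played by $e(gc,s)$.

For (ii), note that $\beta$ and $\beta^{-1}$ are morphisms $x_n\to x_n$. So replacing $p_n$ by $\beta\circ p_n$ preserves (G). The limit of the new sequence is again $\ov M$, with $\beta\pi_n$ in the role of $\pi_n$ and $e^n(c,s)$ in the role of $e^n(c,\beta s)$. Take for $B$ the homeomorphism from the new limit to the old one.
\end{proof}

Let $A_n(c)=[x_n(c),\phi_{q_n}(c,1)]\subseteq[0,1]$. This interval contains $\pi_ne(c,s)$ for all $s\in[0,1]$, and $q_n$ maps its endpoints to $0$ and $1$.

\begin{lemma}\label{L:sep}
Fix a finite clopen partition of $C$. For all large $n$, the intervals $A_n(c)$ and $A_n(c')$ are disjoint whenever $c$ and $c'$ lie in different pieces.
\end{lemma}

\begin{proof}
Let $p$ be a line map that, on $[0,1]$, runs back and forth between $0$ and $1$, with one increasing lap for each piece. Let $x(c)$ be the left endpoint of the lap assigned to the piece of $c$. Then $p\colon x\to x_0$ is a morphism. For large $n$, (G) gives $q_n=p\circ r$ with $r\colon x_n\to x$. By \eqref{E:hit}, $r$ maps $A_n(c)$ onto the lap of $c$. The increasing laps are pairwise disjoint.
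\end{proof}

\subsection{Twists}

The following lemma moves the points $e(c,s)$ in directions that depend on $c$.

\begin{lemma}\label{L:twist}
Let $b\colon C\to\{-1,0,1\}$ be continuous, and let $\mathcal U$ be a neighborhood of the identity in $\Homeo(\ov M)$. For all large $n$, there is $\eta>0$ with the following property.

Let $\Lambda\subseteq(0,1)$ be a finite union of disjoint closed intervals of length less than $\eta$, containing no turning value of $q_n$. Let $\tau$ be an increasing line map equal to the identity outside $\Lambda+\Z$. Then there is $B\in\mathcal U$ commuting with $S$ such that
\[
Be(c,s)=e(c,\tau^{b(c)}s)\qquad\text{and}\qquad qBz\in\{\tau^{-1}qz,\,qz,\,\tau qz\}\ \text{ for all }z\in M.
\]
\end{lemma}

\begin{proof}
Let $n$ be as in Lemma~\ref{L:sep} for the partition given by $b$. Taking $n$ large, we also find $\eta'>0$ such that $\mathcal U$ contains every homeomorphism $B$ that fixes both points of $\ov M\setminus M$ and satisfies $|\pi_nB-\pi_n|\leq\eta'$ on $M$. Let $\eta$ be $\eta'$ times the least absolute value of a slope of $q_n$.

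Each component of $q_n^{-1}(\Lambda)$ is mapped by $q_n$ homeomorphically onto a component of $\Lambda$, so its length is less than $\eta'$. It is either contained in $A_n(c)$ or disjoint from it, because $0,1\notin\Lambda$. On a component contained in some $A_n(c)$, define $\beta$ as the homeomorphism of this component with $q_n\beta=\tau^{b(c)}q_n$. This is unambiguous by the choice of $n$. Let $\beta$ be the identity on the rest of $[0,1]$, and extend it to a line map.

Then $\beta$ is increasing, fixes $0$ and the values of $x_n$, and is within $\eta'$ of the identity. It maps $A_n(c)$ onto itself, with $q_n\beta=\tau^{b(c)}q_n$ there. Hence $\beta\phi_{q_n}(c,s)=\phi_{q_n}(c,\tau^{b(c)}s)$. Now apply Lemma~\ref{L:hom}(ii) and \eqref{E:e}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:lim}]
For $c\in C$, let $b(c)=(b_k(c))_k$ be its component in $\{-1,0,1\}^\N$. Put $\Omega_k=\prod_{j\leq k}\{0,\dots,N_j\}$.

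\smallskip
\emph{Step 1: an infinite twist.} By recursion on $k$, we define increasing piecewise linear maps $\lambda_s\colon[0,1]\to[0,1]$, $s\in\Z^k$, with pairwise disjoint ranges $I_s$, a line map $\tau_k$, and a homeomorphism $B_k$ of $\ov M$. Start with $\lambda_\emptyset=\mathrm{id}$.

At stage $k$, fix a neighborhood $\mathcal U$ of the identity such that, for $B\in\mathcal U$, the maps $BB_{k-1}\cdots B_1$ and $B_{k-1}\cdots B_1$ are within $2^{-k}$ in a fixed complete metric on $\Homeo(\ov M)$. Apply Lemma~\ref{L:twist} to $b_k$ and $\mathcal U$, obtaining $n_k\geq k$ and $\eta$. Choose a closed rational interval $J_k\subseteq(1/3,2/3)$ such that the components of
\[
\Lambda_k=\bigcup_{s\in\Omega_{k-1}}\lambda_s(J_k)
\]
have length less than $\min(\eta,1/k)$ and contain no turning value of $q_{n_k}$. Let $\alpha_k$ be a piecewise linear homeomorphism of $[0,1]$ that is the identity outside $J_k$ and moves all interior points of $J_k$ to the right. Let $\ell_k$ be an increasing affine map of $[0,1]$ onto a rational subinterval of $J_k$ that is disjoint from its image under $\alpha_k$. Put
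\[
\lambda_{(s,i)}=\lambda_s\circ\alpha_k^i\circ\ell_k\qquad(s\in\Z^{k-1},\ i\in\Z).
\]
The intervals $I_{(s,i)}\subseteq\lambda_s(J_k)$ are disjoint and ordered according to $i$. Let $\tau_k=\lambda_s\alpha_k\lambda_s^{-1}$ on $I_s$ for $s\in\Omega_{k-1}$, and let $\tau_k$ be the identity on the rest of $[0,1]$. Let $B_k\in\mathcal U$ be given by Lemma~\ref{L:twist} for $\Lambda_k$ and $\tau_k$.

The limit $B_\infty=\lim_kB_k\cdots B_1$ exists in $\Homeo(\ov M)$ and commutes with $S$. Writing $\mathbf 1_j$ for the $j$-th unit vector, we have, for $s\in\Z^k$ and $j\leq k$,
\begin{equation}\label{E:addr}
\tau_j^{\pm1}\circ\lambda_s=
\begin{cases}
\lambda_{s\pm\mathbf 1_j},&\text{if }s\rest(j-1)\in\Omega_{j-1};\\
\lambda_s,&\text{otherwise.}
\end{cases}
\end{equation}

\smallskip
\emph{Step 2: the embedding.} For $\omega\in\Omega$, let $t_\omega$ be the unique point of $\bigcap_kI_{\omega\rest k}$. The map $\omega\mapsto t_\omega$ is continuous and injective. We have $t_\omega\in\Lambda_k$ for all $k$, and turning values of $q_n$ are turning values of $q_{n+1}$. So $t_\omega$ is not a turning value of any $q_n$, and therefore $\phi_{q_n}(c,\cdot)$ is continuous at $t_\omega$. It follows that $(c,\omega)\mapsto e(c,t_\omega)$ is continuous. It is injective by \eqref{E:e} and Lemma~\ref{L:sep}. Define
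\[
\iota(x,\omega)=e\big((0,x),t_\omega\big),
\]
where $0$ is the zero sequence. By \eqref{E:addr}, the choice of the $B_k$, and continuity,
\begin{equation}\label{E:B}
B_\infty e(c,t_\omega)=e(c,t_{\omega+b(c)})\qquad\text{whenever }\omega,\ \omega+b(c)\in\Omega.
\end{equation}

\smallskip
\emph{Step 3: the functions $U_k$.} Let $\chi\colon[0,1]\to[0,1]$ be continuous, equal to $0$ at the endpoints and to $1$ on $[1/3,2/3]$. For $s\in\Z^k$, let
\[
\Phi_k(s)=N_k^{-1}\max\Big(0,\ \max_{s'}\big(s'_k-\|s-s'\|_\infty\big)\Big),
\]
where $s'$ ranges over the box $\prod_{j<k}\{-1,\dots,N_j+1\}\times\{0,\dots,N_k\}$. The function $\Phi_k$ has finite support, takes values in $[0,1]$, is $1/N_k$-Lipschitz for $\|\cdot\|_\infty$, and equals $s_k/N_k$ on the box. Define
\[
U_k(\lambda_s(u))=\Phi_k(s)\chi(u)\qquad(s\in\Z^k,\ u\in[0,1]).
\]
Let $U_k=0$ on the rest of $[0,1]$, and extend it periodically.

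Since $t_\omega\in\lambda_{\omega\rest k}(J_{k+1})$, we have $U_k(t_\omega)=\omega_k/N_k$. For all large $k$, a given nondegenerate interval containing $t_\omega$ contains one of the two intervals $I_s$ with $s=(\omega_1,\dots,\omega_{k-2},\omega_{k-1}\pm1)$, since they lie on opposite sides of $t_\omega$ and converge to it. On $I_{(s,N_k)}\subseteq I_s$, the function $U_k$ takes the values $0$ and $1$. This proves (ii).

For $z\in M$, we have $qB_\infty z=\lim_l\tau_l^{\epsilon_l}\cdots\tau_1^{\epsilon_1}(qz)$ for some $\epsilon_j\in\{-1,0,1\}$. All $\tau_j$ are the identity outside $(1/3,2/3)+\Z$, so $\lfloor qB_\infty z\rfloor=\lfloor qz\rfloor$. Fix $k$ and work modulo $1$. By \eqref{E:addr}, the map $\tau_k^{\epsilon_k}\cdots\tau_1^{\epsilon_1}$ preserves $\bigcup_{s\in\Z^k}I_s$, and it sends each $\lambda_s(u)$ to some $\lambda_{s'}(u)$ with $\|s-s'\|_\infty\leq1$. For $j>k$, the map $\tau_j$ moves points only within the intervals $\lambda_s([1/3,2/3])$, $s\in\Z^k$, on which $U_k$ is constant. Hence
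\begin{equation}\label{E:U}
|U_kqB_\infty-U_kq|\leq1/N_k.
\end{equation}

\smallskip
\emph{Step 4: extending tight homeomorphisms.} Let $h\colon(K,\theta)\to(K',\theta')$ be tight. For $x\in K$, put
\[
j(x)=\big(\theta'(h(x))-\theta(x),\,x\big)\in C.
\]
The sets $\{0\}\times K$, $j(K)$, and $\{0\}\times K'$ are closed and nowhere dense in $C$. Homeomorphisms between closed nowhere dense subsets of the Cantor set extend to the Cantor set \cite{KR}. So there are $g_1,g_2\in\Homeo(C)$ with $g_1(0,x)=j(x)$ and $g_2(j(x))=(0,h(x))$ for $x\in K$. Let $H=\hat g_2B_\infty\hat g_1$. By Lemma~\ref{L:hom}(i) and \eqref{E:B}, the three factors act in turn by
\[
\iota(x,\theta(x))\mapsto e\big(j(x),t_{\theta(x)}\big)\mapsto e\big(j(x),t_{\theta'(h(x))}\big)\mapsto\iota\big(h(x),\theta'(h(x))\big).
\]
Since $\hat g_1$ and $\hat g_2$ preserve $q$, the estimates in (iii) follow from Step 3, in particular from \eqref{E:U}.
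\end{proof}

\section{Homeomorphisms of the pseudoarc coding labelled compacta}\label{S:conj}

We first choose the numbers $N_k$. Fix a pseudoarc $P_\infty\subseteq[0,1]^2$ and distinct points $a_0,a_1\in P_\infty$. For each $k$, choose a path $\rho_k\colon[0,1]\to[0,1]^2$ from $a_0$ to $a_1$ whose range is within Hausdorff distance $1/k$ of $P_\infty$. Choose $N_k\geq2$ so that
\begin{equation}\label{E:N}
|s-s'|\leq1/N_k\ \Rightarrow\ |\rho_k(s)-\rho_k(s')|\leq1/k.
\end{equation}

\begin{theorem}\label{T:code}
There is a Borel assignment of homeomorphisms $f_{K,\theta}\in\Homeo(P)$ to labelled compacta $(K,\theta)$ with the following properties.
\begin{enumerate}
\item[(i)] The set of fixed points of $f_{K,\theta}$ is the union of a subcontinuum and a point. All other points are wandering.
\item[(ii)] Each conjugacy $F$ from $f_{K,\theta}$ to $f_{K',\theta'}$ induces a loose homeomorphism $h_F\colon K\to K'$. The map $F\mapsto h_F$ is continuous and respects composition.
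\item[(iii)] Each tight homeomorphism $K\to K'$ equals $h_F$ for some conjugacy $F$.
\end{enumerate}
\end{theorem}

\subsection{The construction}

We use the objects of Theorem~\ref{T:lim}, and denote the two points of $\ov M\setminus M$ by $\pm\infty$.

Partition the nonnegative integers into consecutive finite intervals $W_1,W_2,\dots$, and choose numbers $\psi_n\in[0,1]$, so that the following holds. On $W_k$, the sequence $(\psi_n)$ begins and ends with $0$, changes by at most $1/N_k$ at each step, and has both a run of $2k+1$ zeros and a run of $2k+1$ ones. Let $n^0_k$ and $n^1_k$ be the midpoints of these two runs. Define $\rho\colon\R\to[0,1]^2$ by
\[
\rho(t)=a_0\quad(t<0),\qquad\rho(t)=\rho_k\big(\psi_{\lfloor t\rfloor}U_k(t)\big)\quad(\lfloor t\rfloor\in W_k).
\]
The map $\rho$ is continuous, since each $U_k$ vanishes on $\Z$. By Theorem~\ref{T:lim}(ii), $U_k$ is onto $[0,1]$ for large $k$, so the set of limit points of $\rho(t)$ as $t\to+\infty$ is $P_\infty$. By \eqref{E:N},
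\begin{equation}\label{E:slow}
|\rho(qHz)-\rho(qz)|\to0\quad\text{as }z\to\pm\infty,
\end{equation}
both for $H=S$ and for every $H$ as in Theorem~\ref{T:lim}(iii).

Write $z\mapsto[z]$ for the covering map $M\to\Psi$. Let $\nu\colon\hat\Psi\to\Psi$ be given by Theorem~\ref{T:lewis}, with $\hat\Psi\subseteq Q$, and let
\[
\hat M=\{(z,w)\in M\times\hat\Psi:[z]=\nu(w)\}.
\]

Now fix a labelled compactum $(K,\theta)$, and write $\tilde x=\iota(x,\theta(x))$ for $x\in K$. The set
\[
Z=\{\pm\infty\}\cup\{S^n\tilde x:n\in\Z,\ x\in K\}
\]
is closed in $\ov M$. Let $\delta(z)$ be the distance from $z$ to $Z$ in a fixed metric on $\ov M$ bounded by $1$. For $(z,w)\in\hat M$, put
\[
\langle z,w\rangle=\big(z,\ \delta(z)w,\ \rho(qz)\big)\in\ov M\times Q\times[0,1]^2.
\]
Let $X$ be the closure of the set of these points, and let $\pi\colon X\to\ov M$ be the first projection. The fibers of $\pi$ are as follows:
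\begin{enumerate}
\item[---] over $z\in M\setminus Z$, a copy of the pseudoarc $\nu^{-1}([z])$;
\item[---] over $z\in Z\setminus\{+\infty\}$, a single point, which we identify with $z$;
\item[---] over $+\infty$, the set $\{+\infty\}\times\{0\}\times P_\infty$, which we identify with $P_\infty$.
\end{enumerate}

\begin{lemma}\label{L:pa}
The space $X$ is a pseudoarc.
\end{lemma}

\begin{proof}
By Lemma~\ref{L:atomic}, it suffices to check that the nondegenerate fibers of $\pi$ are terminal. Let $A$ be a continuum that meets the fiber over $z$ and is not contained in it.

Suppose that $z\in M\setminus Z$. Take a closed neighborhood $U\subseteq M\setminus Z$ of $z$ that is mapped injectively to $\Psi$. Then $\langle z',w\rangle\mapsto w$ is a fiber-preserving homeomorphism from $\pi^{-1}(U)$ onto $\nu^{-1}([U])$. By boundary bumping, $A$ has a subcontinuum in $\pi^{-1}(U)$ that meets the fiber over $z$ and is not contained in it. This subcontinuum contains the fiber, because the fibers of $\nu$ are terminal.

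Suppose that $z=+\infty$. Then $q\pi(A)$ contains a half-line $[t,\infty)$. So $A$ contains points with third coordinate $\rho(t')$ for every $t'\geq t$. As $t'\to\infty$, these points accumulate at all points of $P_\infty$. Hence $P_\infty\subseteq A$.
\end{proof}

Consider a second labelled compactum $(K',\theta')$, with $Z'$ and $X'$ defined as above. Let $H\in\Homeo(\ov M)$ commute with $S$, fix $\pm\infty$, map $Z$ onto $Z'$, and satisfy \eqref{E:slow}. Let $\hat H\in\Homeo(\hat\Psi)$ be a lift of the homeomorphism of $\Psi$ induced by $H$. Define $F\colon X\to X'$ to be the identity over $\pm\infty$, and let
\begin{equation}\label{E:F}
F\langle z,w\rangle=\langle Hz,\hat Hw\rangle'.
\end{equation}
This is a well-defined bijection, since $H(Z)=Z'$. It is continuous over $M$, since $(z,w)\mapsto\langle z,w\rangle$ is a quotient map from $\hat M$ onto $\pi^{-1}(M)$. It is continuous at the remaining points by \eqref{E:slow} and because $\delta'(Hz)\to0$ as $z\to\pm\infty$. So $F$ is a homeomorphism.

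In particular, taking $X'=X$, $H=S$, and $\hat H=\mathrm{id}$, we obtain a homeomorphism $f$ of $X$ with
\[
f\langle z,w\rangle=\langle Sz,w\rangle .
\]
Its set of fixed points is $P_\infty\cup\{-\infty\}$. All other points are wandering, since $q\pi f=q\pi+1$.

\subsection{Recovering the labelled compactum}

\begin{lemma}\label{L:rec}
A point $y\in\pi^{-1}(M)$ belongs to $\tilde Z=\{f^n\tilde x:n\in\Z,\ x\in K\}$ if and only if every nondegenerate continuum $A\subseteq X$ containing $y$ satisfies
\[
\limsup_{n\to+\infty}\diam f^n(A)>0.
\]
\end{lemma}

\begin{proof}
If $y\notin\tilde Z$, let $A$ be the fiber of $\pi$ containing $y$. It is nondegenerate. Points of $f^n(A)$ differ only in the second coordinate, which is scaled by $\delta(S^n\pi y)\to0$. So $\diam f^n(A)\to0$.

For the converse, we may assume that $y=\tilde x$. Let $A\ni y$ be a nondegenerate continuum. The fiber of $\pi$ containing $y$ is a point, and the fibers of $q$ are totally disconnected. So $q\pi(A)$ is a nondegenerate interval containing $q\tilde x\in(0,1)$. By Theorem~\ref{T:lim}(ii), for large $k$, the function $U_k$ takes the values $0$ and $1$ on $q\pi(A)\cap(0,1)$. Then $f^{n_k^1}(A)$ contains points with third coordinates $a_0$ and $a_1$.
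\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:code}]
We first verify (i)--(iii) for the systems $(X,f)$. Point (i) was noted above.

(ii) Let $F$ be a conjugacy from $(X,f)$ to $(X',f')$. It preserves the set of non-fixed points, so $F(\tilde Z)=\tilde Z'$ by Lemma~\ref{L:rec}. The map $(n,x)\mapsto f^n\tilde x$ is a homeomorphism from $\Z\times K$ onto $\tilde Z$. Thus the formula
\[
F(\tilde x)=(f')^{m(x)}\big(\widetilde{h_F(x)}\big)
\]
defines a continuous, hence bounded, function $m\colon K\to\Z$ and a continuous map $h_F\colon K\to K'$. The assignment $F\mapsto h_F$ is continuous and respects composition. In particular, $h_F$ is a homeomorphism.

For every $y\in\pi^{-1}(M)$, we have $f^{n^0_k}(y)\to a_0$, because of the runs of zeros. The same holds in $X'$. Consequently, $F(a_0)=a_0$.

Suppose that $h_F$ is not loose. Replacing $F$ by its inverse if necessary, we find, for infinitely many $k$, points $x_k\in K$ with $\theta_k(x_k)=0$ and $\theta'_k(h_F(x_k))=N_k$. Let $y_k=f^{n^1_k}(\tilde x_k)$. By Theorem~\ref{T:lim}(ii), the third coordinate of $y_k$ is $\rho_k(0)=a_0$. Once $k\geq\max|m|$, the third coordinate of $F(y_k)$ is $\rho_k(1)=a_1$. So $y_k\to a_0$ and $F(y_k)\to a_1$ along these $k$. This contradicts $F(a_0)=a_0$.

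(iii) Given a tight $h$, take $H$ from Theorem~\ref{T:lim}(iii). It maps $Z$ onto $Z'$ and satisfies \eqref{E:slow}. A lift $\hat H$ exists by Theorem~\ref{T:lewis}. The homeomorphism $F$ given by \eqref{E:F} conjugates $f$ to $f'$, because $H$ commutes with $S$. Clearly $h_F=h$.

It remains to transfer the systems to $P$ in a Borel way. For fixed $(z,w)\in\hat M$, the point $\langle z,w\rangle$ is a Borel function of $(K,\theta)$. Using a countable dense subset of $\hat M$, we see that $X$ and the graph of $f$ are Borel functions of $(K,\theta)$ with values in hyperspaces. Embed $\ov M\times Q\times[0,1]^2$ and $P$ into a face of $Q$, so that their closed subsets are Z-sets. By Lemma~\ref{L:pa} and the homeomorphism extension theorem for Z-sets \cite[Theorem~5.3.7]{vM}, each $X$ lies in the $\Homeo(Q)$-orbit of $P$. The left cosets of the stabilizer of $P$ have a Borel transversal \cite[Theorem~12.17]{Ke}. So we can choose $g_X\in\Homeo(Q)$ with $g_X(P)=X$ as a Borel function of $X$. Put $f_{K,\theta}=g_X^{-1}fg_X\rest P$. Its graph is a Borel function of $(K,\theta)$. Passing to the graph is a continuous injection on $\Homeo(P)$, so $f_{K,\theta}$ is a Borel function of $(K,\theta)$ as well.
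\end{proof}

\subsection{Proofs of the main theorems}

For a Banach space $E$, let $f_E=f_{K_E,\theta^E}$.

\begin{proof}[Proof of Theorem~\ref{T:main}]
By Theorems~\ref{T:ban} and~\ref{T:code}, the map $E\mapsto f_E$ is Borel. If $E$ and $E'$ are isometric, there is a tight homeomorphism $K_E\to K_{E'}$, so $f_E$ and $f_{E'}$ are conjugate. If $f_E$ and $f_{E'}$ are conjugate, there is a loose homeomorphism $K_E\to K_{E'}$, so $E$ and $E'$ are isometric. By \cite{Me}, every orbit equivalence relation of a Borel action of a Polish group is Borel reducible to isometry of separable Banach spaces. The last assertion is Theorem~\ref{T:code}(i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:quot}]
Let $E=C(Q)$ and $f=f_E$. Every Polish group is isomorphic to a closed subgroup of $\Homeo(Q)$ \cite{Us}, and hence to a closed subgroup $G$ of $\Iso(E)$. Let $\mathcal A$, $\mathcal B$, and $\gamma$ be as in Theorem~\ref{T:ban}(iii). By Theorem~\ref{T:code}(ii), the set
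\[
\Gamma=\{F\in\Homeo(P):Ff=fF,\ h_F\in\mathcal A\}
\]
is a closed subgroup of $\Homeo(P)$, and $h_F\in\mathcal B$ for all $F\in\Gamma$. The homomorphism $F\mapsto\gamma(h_F)$ from $\Gamma$ to $\Iso(E)$ is Borel, hence continuous. It is onto by Theorem~\ref{T:code}(iii). The preimage of $G$ is a closed subgroup of $\Gamma$ that is mapped continuously onto $G$. This map is open by the open mapping theorem for Polish groups.
\end{proof}

\appendix

\section{Terminal decompositions into pseudoarcs}\label{A:cont}

We use two published theorems. A continuum $X$ has {\bf span zero} if every subcontinuum of $X\times X$ whose two projections are equal meets the diagonal.

\begin{theorem}[Lewis \cite{Le85}]\label{T:lewis}
For every one-dimensional continuum $\Psi$, there are a continuum $\hat\Psi$ and a continuous open surjection $\nu\colon\hat\Psi\to\Psi$ whose fibers are pseudoarcs terminal in $\hat\Psi$, such that for every $H\in\Homeo(\Psi)$ there is $\hat H\in\Homeo(\hat\Psi)$ with $\nu\hat H=H\nu$.
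\end{theorem}

\begin{theorem}[Hoehn--Oversteegen \cite{HO}]\label{T:HO}
A nondegenerate hereditarily indecomposable continuum of span zero is a pseudoarc.
\end{theorem}

The following consequence is of a standard kind. We include a proof.

\begin{lemma}\label{L:atomic}
Let $X$ be compact metrizable, and let $\pi\colon X\to Y$ be a continuous surjection onto a pseudoarc. If each fiber of $\pi$ is a point or a terminal pseudoarc, then $X$ is a pseudoarc.
\end{lemma}

\begin{proof}
The space $X$ is connected, since $Y$ and the fibers are. Each subcontinuum of $X$ lies in a fiber or is the full preimage of a subcontinuum of $Y$. As $Y$ and the fibers are hereditarily indecomposable, any two intersecting subcontinua of $X$ are nested. So $X$ is hereditarily indecomposable.

Recall that if $N$ is chainable and $A\subseteq N\times N$ is a continuum one of whose projections contains the other, then $A$ meets the diagonal. Indeed, for each continuous $\varphi\colon N\to\R$, the function $\varphi(y_1)-\varphi(y_2)$ vanishes somewhere on $A$ by the intermediate value theorem, and $\varphi$ can be taken with arbitrarily small fibers.

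Let $A\subseteq X\times X$ be a continuum with $\pr_1A=\pr_2A$. Its image in $Y\times Y$ contains a point $(y,y)$. Let $N=\pi^{-1}(y)$. If $A\subseteq N\times N$, then $A$ meets the diagonal. Otherwise, let $A_0$ be a component of $A\cap(N\times N)$. By boundary bumping, $A_0$ is the intersection of a decreasing sequence of subcontinua $A_n$ of $A$, none of which is contained in $N\times N$. Since $N$ is terminal, one projection of each $A_n$ contains $N$. So one projection of $A_0$ equals $N$, and $A_0$ meets the diagonal. Thus $X$ has span zero, and Theorem~\ref{T:HO} applies.
\end{proof}

\section{Amalgamation of marked lines}

\begin{lemma}\label{L:amal}
For all morphisms $p_1\colon x_1\to x$ and $p_2\colon x_2\to x$ between markings, there are a marking $x_3$ and morphisms $r_i\colon x_3\to x_i$, $i=1,2$, with $p_1\circ r_1=p_2\circ r_2$.
\end{lemma}

\begin{proof}
Let $\mathcal W=\{(s,t)\in(-\infty,1]^2:p_1(s)=p_2(t)\}$. This is a locally finite union of rational points and of segments with rational endpoints, none of them horizontal or vertical. We say that two points are {\bf joined} if there is a path in $\mathcal W$ between them. All nontrivial paths below can be taken piecewise linear, with neither coordinate constant on any interval. The mountain climbing theorem for piecewise linear maps \cite{GPY} gives the following.
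\begin{enumerate}
\item[(C1)] Let $u<v$. For $i=1,2$, let $A_i\subseteq(-\infty,1]$ be an interval with endpoints $a_i,b_i$ such that $p_i(A_i)=[u,v]$, $p_i(a_i)=u$, and $p_i(b_i)=v$. Then $(a_1,a_2)$ and $(b_1,b_2)$ are joined within $A_1\times A_2$.
\end{enumerate}
We also need the following consequence, and its version with the coordinates interchanged.
\begin{enumerate}
\item[(C2)] Let $a\leq a'\leq1$ and $p_1(a)=p_1(a')=1$. Let $A\subseteq(-\infty,1]$ be an interval with $p_2(A)\supseteq p_1([a,a'])$, and let $b\in A$ satisfy $p_2(b)=1$. Then $(a,b)$ and $(a',b)$ are joined within $[a,a']\times A$.
\end{enumerate}
To see this for $a<a'$, let $p_1$ attain its minimum $u$ on $[a,a']$ at $a''$, and let $b''\in A$ be a point nearest to $b$ with $p_2(b'')=u$. By (M1) and (C1), both points are joined to $(a'',b'')$.

We first check that $(0,0)$ is joined to $(1,1)$. Take a rational $u$ smaller than all values of $p_1$ and $p_2$ on $[0,1]$, and let $l_i$ be the largest $t<0$ with $p_i(t)=u$. By (M1) and periodicity, $p_i([l_i,0])=[u,0]$ and $p_i([l_i,1])=[u,1]$. By (C1), the point $(l_1,l_2)$ is joined to both $(0,0)$ and $(1,1)$.

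Next, fix $c\in C$, and let $y_i=\phi_{p_i}(c,1)$. The intervals $p_i([y_i,1])$ both have maximum $1$. By symmetry, assume that $p_1([y_1,1])\supseteq p_2([y_2,1])$. Using (C1) once and then (C2) twice, join
\begin{enumerate}
\item[---] $(x_1(c),x_2(c))$ to $(y_1,y_2)$ within $[x_1(c),y_1]\times[x_2(c),y_2]$;
\item[---] $(y_1,y_2)$ to $(y_1,1)$ within $[y_1,1]\times[y_2,1]$;
\item[---] $(y_1,1)$ to $(1,1)$ within $[y_1,1]\times(-\infty,1]$.
\end{enumerate}
Along the resulting path $\gamma_c$, the $i$-th coordinate stays $\geq x_i(c)$ until it first reaches $1$. We may assume that $\gamma_c$ depends only on the pair $(x_1(c),x_2(c))$, so there are only finitely many such paths.

Define $(r_1,r_2)\colon[0,1]\to\mathcal W$ as follows. Go from $(0,0)$ to $(1,1)$, and then traverse each of the paths $\gamma_c$ first backward and then forward. Let $x_3(c)$ be the time at which the forward traversal of $\gamma_c$ begins. Extend $r_1$ and $r_2$ to line maps. Then $p_1\circ r_1=p_2\circ r_2$. Condition (M1) holds because $\mathcal W\subseteq(-\infty,1]^2$, and (M2) holds by the choice of $\gamma_c$.
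\end{proof}

\end{document}
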